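\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\EF}{\Pi^{\mathrm{EF}}}
\newcommand{\et}{\pi_1^{\mathrm{et}}}
\newcommand{\Kb}{\overline K}

\begin{document}
\title[Specialization of the fundamental group scheme]{Vector bundles trivialized by proper morphisms and the specialization of the fundamental group scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we construct a smooth projective surface over an unramified $p$--adic ring whose special fibre has trivial Nori fundamental group scheme and whose generic fibre has infinite \'etale fundamental group. The universal covering of the complex fibre can even be Stein. We obtain the same phenomenon in equal characteristic, where the group which disappears can also be $\mathrm{PSL}_2(\FF_q)$. For $p\ge5$ we determine the cocompact Fuchsian groups which can disappear in this way.
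\end{abstract}

\maketitle

\section{Introduction}

Biswas and dos Santos \cite{BdS1,BdS2} identify the representations of Nori's fundamental group scheme $\EF$ of a smooth projective variety with the vector bundles which some proper surjective morphism makes trivial. This paper is about the behaviour of these bundles in smooth families.

That is the problem for which a fundamental group scheme was first requested. The \'etale fundamental group may shrink under reduction modulo $p$. At the end of \cite[X]{SGA1}, Grothendieck suggests that torsors under infinitesimal group schemes should make up for the loss, so that the ``true'' fundamental groups of the fibres would form a flat family. A footnote there records that Artin disproved flatness using curves of genus at least two; see also \cite[\S1]{An}. Much less than flatness would still give a specialization theory, and the least one can ask is this:
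\begin{quote}
\emph{If $\EF$ of the special fibre is trivial, is the geometric generic fibre simply connected, or is its fundamental group at least finite?}
\end{quote}
Under this hypothesis the generic fibre has no nontrivial Galois covering of degree prime to $p$ and, in characteristic zero, no nontrivial abelian covering (Proposition \ref{necessary}). Nevertheless, both answers are negative. Write
\[
\Delta(a,b,c)=\langle \gamma_0,\gamma_1,\gamma_\infty\mid \gamma_0^a=\gamma_1^b=\gamma_\infty^c=\gamma_0\gamma_1\gamma_\infty=1\rangle .
\]
By a \emph{family} over a discrete valuation ring we mean a smooth projective scheme with geometrically connected fibres.

\begin{thm}\label{main}
Let $p$ be a prime and $n\ge2$ an integer.

\emph{(i)} Let $R\subset\CC$ be a strict henselization of $\ZZ_{(p)}$, with residue field $k$. Let $a,b\ge2$ be coprime integers not divisible by $p$, and let $r\ge1$. There is a family $X/R$ of relative dimension $n$ such that
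\[
\EF(X_k)=1\qquad\text{and}\qquad\pi_1(X(\CC))\cong\Delta(a,b,p^r).
\]
If $1/a+1/b+1/p^r<1$, there is also a family of relative dimension $n$ with $\EF(X_k)=1$ for which the universal covering of $X(\CC)$ is Stein.

\emph{(ii)} Let $k$ be algebraically closed of characteristic $p$, let $R=k[[\pi]]$ have fraction field $K$, and let $q\ge4$ be a power of $p$. There is a family $X/R$ of relative dimension $n$ such that
\[
\EF(X_k)=1\qquad\text{and}\qquad\et(X_{\Kb})\cong\mathrm{PSL}_2(\FF_q).
\]
There is another one, with $\EF(X_k)=1$, for which an open subgroup of $\et(X_{\Kb})$ is the fundamental group of a smooth projective curve of genus at least two.

\emph{(iii)} Assume $p\ge5$. A cocompact Fuchsian group is isomorphic to $\pi_1(X(\CC))$, for a family $X$ with $\EF(X_k)=1$ over some discrete valuation ring in $\CC$ with algebraically closed residue field $k$ of characteristic $p$, if and only if it is perfect and has no nontrivial finite quotient of order prime to $p$.
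\end{thm}

The triple $(2,3,p)$ gives an infinite group for $p\ge7$, as do $(3,7,2)$, $(2,7,3)$ and $(2,7,5)$ for the remaining primes. On the special fibres of the theorem, every vector bundle trivialized by a proper surjective morphism is trivial. By the theorems of Esnault and Mehta \cite{EM1,EM2}, so is every stratified bundle and every Nori semistable bundle. Moreover, no nontrivial \'etale Galois covering of the geometric generic fibre extends to a torsor over the family under a finite flat group scheme (Proposition \ref{necessary}). Thus the torsors classified in \cite{HdS} can miss all of an infinite fundamental group.

The families are built in Section \ref{s3}, and the assertion on the special fibres is Theorem \ref{special}. Parts (i), (ii) and (iii) are then proved in Sections \ref{mixed}, \ref{equal} and \ref{fuchs}.

The construction is a relative form of that of Godeaux and Serre \cite{Se}, which Raynaud \cite{Ra} applied to finite flat group schemes; see \cite{KV} for a version over stacks and \cite{Ba} for its recent use in realizing finite group schemes as fundamental group schemes. Taking $\mu_p$ as the group already gives simply connected special fibres with non-simply connected generic fibre, but there the lost covering survives as a $\mu_p$--torsor, as Grothendieck expected. Multiple fibres in characteristic $p$ and their effect on \'etale coverings are studied in \cite{KU} and \cite{Mi}. The point here is that an infinitesimal inertia group can be placed on a single fibre in such a way that it is detected by no global torsor, although its generic fibre produces many.

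\section{Preliminaries}

\subsection{Notation and terminology}
The letter $R$ denotes a discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$ of characteristic $p>0$. A \emph{finite extension} of $R$ is a discrete valuation ring dominating $R$ whose fraction field is finite over $K$; its residue field is again $k$. The letter $\kappa$ stands for either of the fields $k$ and $\Kb$. Base points are omitted.

A vector bundle on a smooth projective $k$--variety $Z$ is \emph{essentially finite} if it is associated to a torsor under a finite group scheme. These bundles are the representations of $\EF(Z)$ \cite{No76,No82}, so $\EF(Z)=1$ means that all of them are trivial.

We use two classical properties of a smooth complete intersection surface in projective space over an algebraically closed field. It is connected and simply connected \cite[XII, 3.5]{SGA2}, also in the topological sense over $\CC$, and it has no nonzero regular $1$--form \cite[XI, 1.5]{SGA7}.

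We shall also use the following remark. Let $\mathcal G$ be a Grassmannian or a projective space over $R$. Given dense open subsets of $\mathcal G_k$ and of $\mathcal G_{\Kb}$, some point of $\mathcal G(R)$ lies in both. Indeed, the lifts of a given $k$--point are Zariski dense in the generic fibre. We call such an $R$--point \emph{general}.

\subsection{Varieties with trivial fundamental group scheme}

The following criterion is well known.

\begin{lem}\label{criterion}
Let $Z$ be a smooth projective $k$--variety with $\et(Z)=1$ and $H^0(Z,\Omega^1_Z)=0$. Then $\EF(Z)=1$.
\end{lem}

\begin{proof}
Let $E$ be associated to a torsor $Q$ under a finite group scheme $G$. The \'etale covering $Q/G^0$ has a section, so we may assume that $G$ is infinitesimal. Then $G$ acts trivially on a high Frobenius twist of any representation, and $(F^j)^*E$ is trivial for large $j$, where $F$ is the absolute Frobenius of $Z$.

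It now suffices to show that $E$ is trivial as soon as $F^*E$ is. In a trivialization of $F^*E$, the canonical connection is $d+A$, where $A$ is a matrix of regular $1$--forms. So $A=0$, and $E$ is trivial by Cartier descent.
\end{proof}

Next we record what the triviality of $\EF$ does imply in a family.

\begin{prp}\label{necessary}
Let $X/R$ be a family with $\EF(X_k)=1$, and let $R'$ be a finite extension of $R$.

(1) A vector bundle on $X_{R'}$ whose restriction to $X_k$ is essentially finite is trivial.

(2) A torsor over $X_{R'}$ under a finite flat $R'$--group scheme is the pull--back of a finite $R'$--scheme.

(3) The group $\et(X_{\Kb})$ has no nontrivial finite quotient of order prime to $p$. If $K$ has characteristic zero, it has no nontrivial finite abelian quotient.
\end{prp}

\begin{proof}
The kernel of Frobenius on $H^1(X_k,\OO)$ is $H^1(X_k,\alpha_p)$, and its fixed points form $H^1(X_k,\ZZ/p)$. Both vanish, so $H^1(X_k,\OO)=0$. A bundle as in (1) is trivial on $X_k$, and this vanishing allows us to lift a basis of sections. The lifts form a basis everywhere, because $X$ is proper. This proves (1).

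The algebra $\mathcal A$ of a torsor satisfies the hypothesis of (1). Hence $\mathcal A=\OO\otimes_{R'}H^0(\mathcal A)$, which gives (2).

The first assertion of (3) is Grothendieck's specialization theorem \cite[X, 3.9]{SGA1}. In characteristic zero, a nontrivial cyclic covering yields a nontrivial torsion line bundle on the generic fibre of some $X_{R'}$. It extends to the regular scheme $X_{R'}$. The extension is torsion, since $X_k$ is an integral principal divisor. This contradicts (1).
\end{proof}

\subsection{Hypersurface sections}

\begin{lem}\label{cut}
Let $X\subset\PP^M_R$ be a family of relative dimension at least $3$ such that $\et(X_k)=1$ and $H^0(X_k,\Omega^1)=0$. Let $S$ be its section by a general hypersurface of sufficiently large degree $\delta$.

(1) The scheme $S$ is a family with $\et(S_k)=1$ and $H^0(S_k,\Omega^1)=0$. We have $\et(S_{\Kb})\cong\et(X_{\Kb})$, and $\pi_1(S(\CC))\cong\pi_1(X(\CC))$ if $R\subset\CC$.

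(2) Given a morphism of projective varieties $X_{\Kb}\to B$ whose fibres have dimension at most $j$, with $j\ge1$, we can arrange that the fibres of $S_{\Kb}\to B$ have dimension at most $j-1$.
\end{lem}

\begin{proof}
Bertini's theorem on $X_k$ and properness show that $S$ is smooth over $R$. The statements on connectedness and fundamental groups are the Lefschetz theorems. For large $\delta$, Serre duality and Serre vanishing on $X_k$ give
\[
H^1(\Omega^1_{X_k}(-\delta))=H^1(\OO_{X_k}(-\delta))=H^2(\OO_{X_k}(-2\delta))=0 .
\]
Therefore $H^0(\Omega^1_{X_k}|S_k)=0$ and $H^1(\OO_{S_k}(-\delta))=0$, and the conormal sequence gives $H^0(\Omega^1_{S_k})=0$.

For (2) we argue as in \cite{KV}. Containing a given subvariety of positive dimension imposes at least $\delta+1$ linear conditions on a hypersurface of degree $\delta$. So, when $\delta\ge\dim B$, a general hypersurface contains no positive dimensional component of any fibre.
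\end{proof}

\section{Threefolds with one infinitesimal multiple fibre}\label{s3}

\subsection{The data on the projective line}\label{data}
Let $T=\PP^1_R$, with coordinate $t$. We shall choose a set $\Sigma$ of disjoint sections of $T$, and put
\[
T^\circ=T\smallsetminus\bigcup_{s\in\Sigma}s,\qquad T_s=T^\circ\cup s .
\]
For each $s\in\Sigma$ we choose a finite flat group scheme $G_s$ over $R$ and a finite flat $T_s$--scheme $U_s$ on which it acts. There are two cases.

\smallskip
\emph{Case A.} Here $R,a,b,r$ are as in Theorem \ref{main}(i), and $q=p^r$. Let $\Sigma=\{0,1,\infty\}$, and set
\[
(e_0,e_1,e_\infty)=(a,b,q),\qquad(t_0,t_1,t_\infty)=(t,\,t-1,\,1/t).
\]
The scheme $U_s$ is given by $z^{e_s}=t_s$, and $G_s=\mu_{e_s}$.

\smallskip
\emph{Case B.} Here $R=k[[\pi]]$ and $q$ is a power of $p$. We fix a divisor $m\ge2$ of $q-1$ and an integer $e_0\ge 2$ prime to $pm$. Let $\Sigma=\{0,\infty\}$. The scheme $U_0$ is given by $z^{e_0}=t$, and $G_0=\mu_{e_0}$. The scheme $U_\infty$ is the inverse image of $T_\infty$ under
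\begin{equation}\label{wild}
\PP^1_R\longrightarrow T,\qquad t=(y^q-\pi^{q-1}y)^m .
\end{equation}
Let $H\subset\mathbb G_a$ be the kernel of $y\mapsto y^q-\pi^{q-1}y$. The group scheme $G_\infty=H\rtimes\mu_m$ acts by $y\mapsto\zeta y+h$. Note that $H_k=\alpha_q$.

\smallskip
In both cases the following properties are immediate.
\begin{enumerate}
\item[(D1)] Each $U_s$ is a smooth affine $R$--curve. Its geometric fibres are integral and have exactly one point above $s$.
\item[(D2)] Over $T^\circ$, the scheme $U_s$ is a $G_s$--torsor, and its algebra is a free $\OO_{T^\circ}$--module.
\item[(D3)] The group scheme $G_{s,\kappa}$ is \'etale unless $s=\infty$ and $\kappa=k$. In that case its identity component is $\mu_q$ or $\alpha_q$, so that its Lie algebra has dimension one.
\end{enumerate}
The quotient stacks $[U_s/G_s]$ glue to a smooth stacky curve over $R$. We shall construct a family which maps to it, although no stack theory is needed.

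\subsection{Construction of the family}

\begin{prp}\label{construction}
There exist a family $X/R$ of relative dimension $3$, a morphism $f:X\to T$ and, for each $s\in\Sigma$, a $G_s$--torsor $Y_s\to f^{-1}(T_s)$ together with an equivariant $T$--morphism $g_s:Y_s\to U_s$, having the following property. Over $\kappa=k$ and over $\kappa=\Kb$, every fibre of $g_s$ is a complete intersection surface in a projective space, and $g_s$ is smooth outside a finite set of points.
\end{prp}

\begin{proof}
Choose an integer $\rho$ which can be written $\rho=N_s\cdot\operatorname{rank}G_s$, with $N_s\ge3$, for every $s$. Let $V_s$ be the sum of $N_s$ copies of the regular representation $R[G_s]$, and let $\PP(V_s)\cong\PP^{\rho-1}_R$ be its space of lines.

\emph{Claim: in each geometric fibre of $\PP(V_s)$, the points with nontrivial stabilizer form a closed subset of codimension at least $N_s$.}

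Over a field, the regular representation of a finite group scheme $G$ is free of rank one over the algebra dual to its function ring \cite[I.8.7]{J}. Its generators form a dense open subset. If $v$ is a generator and $G'\subset G$ is a nontrivial subgroup scheme, the $G'$--module generated by $v$ has dimension $\operatorname{rank}G'>1$. So if $(v_1,\dots,v_{N_s})$ spans a line with nontrivial stabilizer, no $v_i$ is a generator. The Claim follows.

Let $G_s$ act diagonally on $P_s=U_s\times\PP(V_s)$. Its quotient is
\[
P_s/G_s=\operatorname{Proj}\big(\OO(U_s)\otimes\operatorname{Sym}V_s^\vee\big)^{G_s}.
\]
The graded algebra here is finitely generated over $\OO(T_s)$, since the full algebra is finitely generated and integral over it. Over $T^\circ$, the vector bundle associated to $V_s$ and the torsor $U_s$ is the sum of $N_s$ copies of the algebra of $U_s$. By (D2) it is trivial of rank $\rho$. After choosing trivializations, the graded algebras glue, and we obtain a projective $T$--scheme $P$ which restricts to $P_s/G_s$ over $T_s$ and to $T^\circ\times\PP^{\rho-1}$ over $T^\circ$.

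Let $P_s^\circ\subset P_s$ be the open subscheme where the action is free. It contains everything above $T^\circ$. The images of the $P_s^\circ$ form an open subscheme $P^\circ\subset P$, and $P_s^\circ$ is a $G_s$--torsor over its image \cite[V, 4.1]{SGA3}. Since $P_s^\circ$ is smooth over $R$, so is $P^\circ$, by faithfully flat descent of smoothness along the source. Its geometric fibres are irreducible of dimension $\rho$. By the Claim, the fibres of $P\smallsetminus P^\circ$ have dimension at most $\rho-4$.

Embed $P$ in some $\PP^M_R$, let $\Lambda$ be a general linear subspace of codimension $\rho-3$ defined over $R$, and put $X=P\cap\Lambda$. Then $X_k$ is contained in $P^\circ$, and by Bertini's theorems it is a smooth connected threefold cut out transversally. By properness $X$ is contained in $P^\circ$ and is a family. Define $Y_s=X\times_PP_s$, and let $g_s$ be the projection to $U_s$.

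It remains to study $g_s$ over $\kappa$. Let $\gamma:P_s\to\PP^M$ be the natural morphism. For a point $x\in P_s^\circ(\kappa)$, let $W_x$ be the image under $d\gamma$ of the tangent space to the fibre of $P_s\to U_s$ through $x$. If $\gamma(x)\in\Lambda$ and $\Lambda$ is transversal to $W_x$, then $g_s$ is smooth of relative dimension $2$ at $x$. Passing through $\gamma(x)$ is a condition of codimension $\rho-3$ on $\Lambda$. Failing to be transversal is a further condition of codimension $\dim W_x-(\rho-3)+1$. There are two kinds of points:
\begin{itemize}
\item If $x$ lies above $T^\circ$, then $\gamma$ embeds its fibre, so $\dim W_x=\rho-1$. These points form a variety of dimension $\rho$.
\item If $x$ lies above $s$, then $\dim W_x\ge\rho-2$, because by (D3) the differential of the torsor $P_s^\circ\to P^\circ$ has a kernel of dimension at most one. These points form a variety of dimension $\rho-1$.
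\end{itemize}
In either case, the pairs $(x,\Lambda)$ at which transversality fails form a set of dimension at most that of the Grassmannian. So, for general $\Lambda$, it fails at finitely many points only.

Finally, $P_s\to P_s/G_s$ is finite, so each fibre of $g_s$ is cut out in $\PP^{\rho-1}$ by $\rho-3$ equations of positive degree. It is therefore nonempty, with all components of dimension at least $2$. By the above they have dimension exactly $2$.
\end{proof}

For the rest of this section, $X$ is the family just constructed. An equivariant morphism of torsors gives a cartesian square, so $Y_s=X\times_TU_s$ above $T^\circ$. Hence, on $X_\kappa$, the morphism $f$ is smooth above $T^\circ$ outside a finite set, and its geometric generic fibre is a smooth complete intersection surface.

\subsection{\'Etale coverings of the fibres}
For a closed point $v$ of $T_\kappa$, let $F_v$ be the completion of $\kappa(t)$ at $v$. If $v=s\in\Sigma$, let $M_v$ be the completion of the function field of $U_{s,\kappa}$ at the point above $s$. Otherwise, let $M_v=F_v$.

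\begin{dfn}
A finite separable extension $L$ of $\kappa(t)$ is \emph{admissible} if, for every $v$, each completion of $L$ at a place above $v$ admits an $F_v$--embedding in $M_v$.
\end{dfn}

\begin{lem}\label{covers}
Every connected \'etale Galois covering of $X_\kappa$ is the normalization of $X_\kappa$ in $\kappa(X)\otimes_{\kappa(t)}L$ for an admissible Galois extension $L$. If $\kappa=\Kb$, every admissible Galois extension arises in this way. In particular, $\et(X_{\Kb})$ is the Galois group of the compositum of all admissible extensions of $\Kb(t)$.
\end{lem}

\begin{proof}
We work over $\kappa$. The fundamental group of the generic fibre of $f$ surjects onto $\et(X)$, and the geometric generic fibre is simply connected. So $\et(X)$ is a quotient of the absolute Galois group of $\kappa(t)$. This shows that every connected \'etale Galois covering comes from a Galois extension $L$.

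For an arbitrary finite Galois extension $L$, let $Z\to X$ be the corresponding normalization. Let $C_s$ be the normalization of $U_s$ in $L\otimes_{\kappa(t)}\kappa(U_s)$. Then $L$ is admissible if and only if $C_s\to U_s$ is \'etale for all $s$. The finite $Y_s$--schemes
\[
Z\times_XY_s\qquad\text{and}\qquad C_s\times_{U_s}Y_s
\]
agree above the generic point of $U_s$.

Suppose $Z\to X$ is \'etale. Above the smooth locus of $g_s$ both schemes are normal, so they agree there. That locus surjects onto $U_s$, and hence $C_s\to U_s$ is \'etale.

Conversely, suppose that $\kappa=\Kb$ and that $L$ is admissible. By (D3), $Y_s\to X$ is \'etale, and $C_s\to U_s$ is \'etale by hypothesis. Both schemes are then normal, so they agree, and $Z\to X$ is \'etale. For the last assertion, note that $M_v/F_v$ is Galois when $\kappa=\Kb$, so that the Galois closure of an admissible extension is admissible.
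\end{proof}

\subsection{Triviality of $\EF$ for the special fibre}

\begin{thm}\label{special}
In both cases, $\et(X_k)=1$ and $H^0(X_k,\Omega^1)=0$. Consequently $\EF(X_k)=1$.
\end{thm}

\begin{proof}
Everything in this proof is over $k$.

\emph{\'Etale coverings.} In Case A, the extension $M_\infty/F_\infty$ is purely inseparable, while $M_0$ and $M_1$ are tame of degrees $a$ and $b$. In Case B, the map \eqref{wild} becomes $t=y^{qm}$. So the separable part of $M_\infty/F_\infty$ is tame of degree $m$, while $M_0$ is tame of degree $e_0$. Either way, an admissible Galois extension is tame and is ramified above at most two points, with coprime indices $i,j$. If its degree is $N$ and its genus is $g$, the Hurwitz formula reads
\[
2g-2=-N/i-N/j .
\]
This forces $i=j=N$, and so $N=1$. By Lemma \ref{covers}, $\et(X)=1$.

\emph{Differential forms.} Let $\omega$ be a regular $1$--form on $X$. It restricts to zero on the generic fibre of $f$, which is a smooth complete intersection surface. So $\omega=f^*\theta$ for a rational $1$--form $\theta$ on $T$.

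Above each point of $T^\circ$ there is a point where $f$ is smooth, so $\theta$ is regular on $T^\circ$. Let $s\in\Sigma$ be different from $\infty$. The pull--back of $\omega$ to $Y_s$ is regular, and $g_s$ is smooth at some point above $s$. Hence the pull--back of $\theta$ to $U_s$ is regular. Since $e_s$ is prime to $p$, this means
\[
e_s\operatorname{ord}_s\theta+e_s-1\ge0,
\]
that is, $\operatorname{ord}_s\theta\ge0$. Thus $\theta$ is regular on $\mathbb A^1$. If $\theta\ne0$, it has a pole of order at least $2$ at $\infty$. We shall exclude this.

Let $G^0$ be the identity component of $G_\infty$. The scheme $X'=Y_\infty/G^0$ is \'etale over $X$, and $Y_\infty\to X'$ is a $G^0$--torsor. Let $B$ be the local ring of $Y_\infty$ at a generic point of the fibre above $\infty$, and let $A$ be the local ring of $X'$ at its image. As $g_\infty$ is smooth at this point, $B$ is a discrete valuation ring. It has the uniformizer $z$ in Case A, and $1/y$ in Case B. The ring $A$ is a discrete valuation ring too. By the Kummer sequence for $\mu_q$, or by the analogous sequence for $\alpha_q$, we have
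\[
B=A[\lambda]/(\lambda^q-\varphi),\qquad\varphi\in A .
\]
In Case A, $\varphi$ is a unit and $\lambda$ has the same weight as $z$. In Case B, $\alpha_q$ acts on $\lambda$ by translation, as it does on $y$.

\emph{Claim: the extension $A\subset B$ has ramification index one, and $d\varphi$ is regular and nonzero at the closed point of $\operatorname{Spec}A$.}

In Case A the element $\sigma=z/\lambda$ is invariant, so it belongs to $A$, and it is a uniformizer of $B$. In Case B the element $\eta=y-\lambda$ is invariant, so it belongs to the fraction field of $A$, and it has a simple pole in $B$. This proves the first assertion. It follows that $B/\mathfrak m_AB$ is a field. So $\lambda^q-\overline\varphi$ is irreducible over $A/\mathfrak m_A$, and $\overline\varphi$ is not a $p$--th power. Since $k$ is perfect, $d\overline\varphi\ne0$. The Claim is proved.

In Case A, put $w=1/t=z^q=\varphi\sigma^q$. Then
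\[
\operatorname{ord}_Aw=q,\qquad\frac{dw}w=\frac{d\varphi}\varphi .
\]
Write $\theta=h(w)\,dw/w$. If $\theta$ has a pole of order at least $2$ at $\infty$, then $h$ has a pole at $w=0$. By the Claim, $\omega=h(w)\,d\varphi/\varphi$ is not regular on $\operatorname{Spec}A$, a contradiction.

In Case B, put $u=y^q=\eta^q+\varphi$, so that $t=u^m$. Then
\[
\operatorname{ord}_Au=-q,\qquad du=d\varphi .
\]
Write $\theta=h(t)\,dt$, where $h$ is a polynomial. On $X'$ we have
\[
\omega=m\,u^{m-1}h(u^m)\,d\varphi .
\]
Since $m\ge2$ and $p\nmid m$, this has a pole unless $h=0$.

So $\omega=0$ in both cases, and Lemma \ref{criterion} applies.
\end{proof}

\begin{rmk}\label{dimension}
The two vanishing properties in Theorem \ref{special} are preserved by products, and they hold for projective spaces. Taking a hypersurface section as in Lemma \ref{cut}, or the product with $\PP^{n-3}_R$, we get a family of any relative dimension $n\ge2$ which has these properties and whose generic fibre has the same fundamental group as that of $X$.
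\end{rmk}

\section{The fundamental group of the generic fibre and the groups which can disappear}

\subsection{Triangle groups in mixed characteristic}\label{mixed}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $X$ be the threefold of Case A, and put $\Delta=\Delta(a,b,p^r)$. We work with complex points. Every fibre of $f^{-1}(T^\circ)\to T^\circ$ has a point at which $f$ is smooth, and the general fibre $\Phi$ is connected. Under these two hypotheses, \cite[Lemma 1.5]{No83} gives an exact sequence
\[
\pi_1(\Phi)\longrightarrow\pi_1(f^{-1}(T^\circ))\longrightarrow\pi_1(T^\circ)\longrightarrow1 .
\]
As $\Phi$ is simply connected, the middle group is $\langle\gamma_0,\gamma_1,\gamma_\infty\mid\gamma_0\gamma_1\gamma_\infty=1\rangle$.

The group $\pi_1(X)$ is the quotient of this group by the normal closure of small loops around the components of the fibres above $\Sigma$. On the \'etale $X$--scheme $Y_s$ we have $t_s=z^{e_s}$, and $z$ is a submersion at the general point of each component of the fibre above $s$. Each of these loops is therefore conjugate to $\gamma_s^{e_s}$. Thus $\pi_1(X)\cong\Delta$. Theorem \ref{special} and Remark \ref{dimension} now give the first assertion.

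Assume $1/a+1/b+1/p^r<1$. Then $\Delta$ acts properly discontinuously on the unit disc $D$, with quotient $T(\CC)$ and ramification index $e_s$ above $s$. Let $\widetilde X$ be the normalization of $X\times_TD$. Near a fibre above $s$, it is locally isomorphic to $Y_s$. So $\widetilde X\to X$ is the unramified Galois covering given by the isomorphism $\pi_1(X)\cong\Delta$, that is, the universal covering. The map $\widetilde X\to D$ is proper.

The family $X^n$ has relative dimension $3n$, and the fibres of $X^n\to T^n$ have dimension $2n$. Applying Lemma \ref{cut} $2n$ times, we obtain a family $S\subset X^n$ of relative dimension $n$ such that $\EF(S_k)=1$, $\pi_1(S(\CC))\cong\Delta^n$, and $S_\CC\to T^n_\CC$ is finite. The universal covering of $S(\CC)$ is its inverse image in $\widetilde X^n$. It maps to $D^n$ properly and with finite fibres, so it is Stein.
\end{proof}

\subsection{Finite simple groups and infinite groups in equal characteristic}\label{equal}

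\begin{proof}[Proof of Theorem \ref{main}(ii)]
Put
\[
d=\gcd(2,q-1),\qquad m=\frac{q-1}d,\qquad e=\frac{q+1}d .
\]
Since $q\ge4$ we have $m\ge2$, and $e$ is prime to $pm$. Let $\ell\ge1$ be prime to $pm$, and let $X$ be the threefold of Case B with $e_0=\ell e$. By Theorem \ref{special} and Remark \ref{dimension}, it suffices to compute $\et(X_{\Kb})$ for this $X$.

Put $\tau=t/\pi^{qm}$. Replacing $y$ by $\pi y$ in \eqref{wild}, we see that $M_\infty$ is obtained from $\Kb((1/\tau))$ by adjoining $\tau^{1/m}$ and a root of $y^q-y=\tau^{1/m}$.

Let $\Gamma=\mathrm{PSL}_2(\FF_q)$ act on a projective line $C$ over $\Kb$ with coordinate $\xi$. Put $u=\xi^q-\xi$. The quotient map is given by Dickson's invariant
\[
\tau=\frac{(\xi^{q^2}-\xi)^{(q+1)/d}}{(\xi^q-\xi)^{(q^2+1)/d}}=\frac{(1+u^{q-1})^{e}}{u^{qm}} ,
\]
which we use to identify $C/\Gamma$ with $T_{\Kb}$. This covering is unramified outside $0$ and $\infty$. The $q(q-1)$ points of $\FF_{q^2}\smallsetminus\FF_q$ lie above $0$, each with ramification index $e$. The points of $\PP^1(\FF_q)$ lie above $\infty$, each with ramification index $qm$.

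At $\xi=\infty$ we have $\tau=u^m(1+u^{1-q})^e$. So $\tau$ has an $m$--th root in $\Kb((1/u))$ of the form
\[
\tau^{1/m}=u+\varepsilon,\qquad\varepsilon\in u^{-1}\Kb[[1/u]] .
\]
By Hensel's lemma, $\varepsilon=\beta^q-\beta$ for some $\beta\in\Kb[[1/u]]$. Then $y=\xi+\beta$ satisfies $y^q-y=\tau^{1/m}$. Comparing degrees, we conclude that the completions of $\Kb(C)$ above $\infty$ are isomorphic to $M_\infty$.

If $\ell=1$, put $C'=C$. If $\ell>1$, enumerate $\FF_{q^2}\smallsetminus\FF_q$ as $\xi_1,\dots,\xi_{q(q-1)}$, and let $C'$ be the smooth projective model of
\[
w^\ell=\prod_i(\xi-\xi_i)^{(-1)^i}.
\]
Since $q(q-1)$ is even, $C'\to C$ is totally ramified at the $\xi_i$ and unramified elsewhere. Its genus $g$ satisfies
\[
2g-2=q(q-1)(\ell-1)-2\ell>0 .
\]

For every $\ell$, all completions of $\Kb(C')$ above a point $v$ are isomorphic to $M_v$. Hence the admissible extensions containing $\Kb(C')$ are exactly the function fields of the connected \'etale coverings of $C'$. By Lemma \ref{covers}, $\et(C')$ is an open subgroup of $\et(X_{\Kb})$. For $\ell>1$ this is the second assertion. For $\ell=1$ the curve $C'=C$ is simply connected, so that $\et(X_{\Kb})=\Gamma$.
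\end{proof}

\subsection{Fuchsian groups}\label{fuchs}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
The two conditions are necessary by Proposition \ref{necessary}(3), since a finitely generated group with no nontrivial finite abelian quotient is perfect.

Conversely, let $\Delta$ be a cocompact Fuchsian group satisfying them. As $\Delta$ is perfect, its genus is zero and its periods are pairwise coprime. As it is Fuchsian, there are at least three periods.

Suppose that three of the periods are not powers of $p$. Then $\Delta$ surjects onto $\Delta(\ell_1,\ell_2,\ell_3)$ for some primes $\ell_i\ne p$. By Dirichlet's theorem there is a prime $\ell$ with
\[
\ell\equiv1\pmod{2\ell_1\ell_2\ell_3},\qquad\ell\equiv2\pmod p .
\]
Choose $\zeta_i\in\FF_\ell^\times$ of order $2\ell_i$, and consider the matrices
\[
g_1=\begin{pmatrix}\zeta_1&1\\0&\zeta_1^{-1}\end{pmatrix},\qquad
g_2=\begin{pmatrix}\zeta_2&0\\x&\zeta_2^{-1}\end{pmatrix},
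\]
where $x\in\FF_\ell$ is such that $g_1g_2$ has trace $\zeta_3+\zeta_3^{-1}$. In $\mathrm{PSL}_2(\FF_\ell)$ the elements $g_1$, $g_2$ and $g_1g_2$ have orders $\ell_1$, $\ell_2$ and $\ell_3$. So $\Delta$ has a nontrivial quotient of order dividing $\ell(\ell^2-1)$. This number is congruent to $6$ modulo $p$, and hence is prime to $p$. This is a contradiction.

Thus at most two periods are not powers of $p$, and by coprimality at most one period is divisible by $p$. It follows that $\Delta=\Delta(a,b,p^r)$ with $a,b,r$ as in part (i), which provides the required family.
\end{proof}

\begin{rmk}
One can see what happens to the bundles which are lost. Let $X/R$ be a family with $\EF(X_k)=1$. Let $E$ be a nontrivial vector bundle on the generic fibre of some $X_{R'}$ which is trivialized by an \'etale covering. By Langton's theorem \cite{Lt}, it has a flat extension whose special fibre $E_0$ is torsion free and slope semistable. If all Frobenius pull--backs of $E_0$ were semistable, then $E_0$ would be a Nori semistable vector bundle by \cite[Theorem 4.1 and Proposition 5.1]{La}. It would then be trivial by \cite[Theorem 1.2]{EM2}, and so would $E$ by Proposition \ref{necessary}(1). So $E_0$ is destabilized by Frobenius. In particular, the question of the Introduction does have a positive answer when Frobenius preserves semistability on $X_k$, for instance when $\mu_{\max}(\Omega^1_{X_k})\le0$ \cite{MR}.
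\end{rmk}

\begin{rmk}
Theorem \ref{main}(iii) shows that the obstructions of Proposition \ref{necessary}(3) are the only ones among cocompact Fuchsian groups, for $p\ge5$. We do not determine which groups occur in general. In particular, we leave open whether every perfect finite group generated by its Sylow $p$--subgroups occurs. In mixed characteristic, the only finite triangle group supplied by part (i) is $\Delta(2,3,5)=A_5$, for $p\le5$.
\end{rmk}

\end{document}
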